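# The Lian–Zuckerman conjecture and its converse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lian–Zuckerman conjecture: every topological vertex operator algebra carries a natural $G_\infty$-structure extending the Lian–Zuckerman product and bracket. No completion and no bound on conformal weights is needed. Strong algebras carry a natural $BV_\infty$-structure, and we find an obstruction when strongness is dropped. We then prove the converse. Every dg Batalin–Vilkovisky algebra is the weight-zero part of a twisted $N=2$ superconformal vertex algebra of any prescribed central charge. Moreover, the homotopy theory of locally finite twisted $N=2$ vertex algebras is equivalent to that of dg BV algebras.

## 1. Introduction

### 1.1. Definitions

We work over a field $k$ of characteristic zero. Vertex algebras are $\mathbb Z\times\mathbb Z$-graded by *degree* (ghost number) and *weight*, and $V_w$ is the part of weight $w$. Weight spaces may be infinite-dimensional and weights may be unbounded below. The zero algebra is allowed. Parity is degree modulo 2, commutators are graded, and Koszul signs are implicit. We write $Y(a,z)=\sum a_{(n)}z^{-n-1}$, and $T$ is the translation operator.

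A *dg vertex algebra* has a square-zero derivation $Q$ of degree 1 and weight 0. A *topological vertex operator algebra* (TVOA) is a dg vertex algebra with a conformal vector $L$ and a vector $G$ of degree $-1$ and weight 2 such that $QG=L$. This includes the algebras of [LZ], [KVZ] and [HZ]. Since $[Q,G_n]=L_n$, the complex $V_w$ is acyclic for $w\ne0$. We put $D=G_{-1}$.

A TVOA is *strong* if
$$[L_m,G_n]=(m-n)G_{m+n},\qquad [G_m,G_n]=0 .$$
For primary $G$ this is equivalent to $G_0^2=0$ [HZ, §4.1]. It implies $[L_m,L_n]=(m-n)L_{m+n}$. BRST complexes of bosonic string backgrounds are strong.

A *twisted $N=2$ algebra* of central charge $c$ is a strong TVOA with two weight-one vectors $J,q$, of degrees $0,1$, whose modes $J_n,Q_n$ satisfy the following: $J_0$ is the degree, $Q_0=Q$, and
$$\begin{aligned}
&[L_m,Q_n]=-nQ_{m+n}, && [L_m,J_n]=-nJ_{m+n}-\tfrac c6m(m+1)\delta_{m+n,0},\\
&[J_m,G_n]=-G_{m+n}, && [G_m,Q_n]=L_{m+n}+nJ_{m+n}+\tfrac c6m(m+1)\delta_{m+n,0},\\
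&[J_m,Q_n]=Q_{m+n}, && [J_m,J_n]=\tfrac c3m\,\delta_{m+n,0},\qquad [Q_m,Q_n]=0 .
\end{aligned}$$
These are the $N=2$ superconformal relations for the conformal vector $L-\frac12TJ$.

A strong or twisted $N=2$ algebra is *locally finite* if every vector lies in a finite-dimensional subspace stable under the modes of index $\geq0$ of the distinguished fields. This is automatic when weights are bounded below.

Gerstenhaber and BV algebras are unital, with a symmetric bracket of degree $-1$. Their operads are $\mathrm{Ger}$ and $\mathrm{BV}$. The operads $G_\infty$ and $BV_\infty$ are the Koszul resolutions of the nonunital versions, as in [GGT, GTV].

### 1.2. Previous results

Lian and Zuckerman [LZ] showed that the operations
$$a_{(-1)}b,\qquad (Da)_{(0)}b \tag{1}$$
make $H(V,Q)$ a Gerstenhaber algebra, with BV operator $G_0$ when $V$ is strong (see also [PS]). They conjectured that this comes from a homotopy structure on $V$. Kimura, Voronov and Zuckerman [KVZ] made the question precise: does every TVOA carry a natural $G_\infty$-structure extending (1)?

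Two partial answers were known.

* Huang and Zhao [HZ] constructed a homotopy Gerstenhaber structure on a locally convex *completion* of $V$, for $V$ strong and locally grading-restricted.
* Gálvez, Gorbounov and Tonks [GGT] constructed a $G_\infty$-structure on $V$ itself, and Gálvez-Carrillo, Tonks and Vallette [GTV] a $BV_\infty$-structure, when all weights are *nonnegative*. This excludes the bosonic string, whose ghost field has weight $-1$; see [Z, §5].

In the converse direction, Figueroa-O'Farrill [F] conjectured that the BV algebra of every topological conformal field theory is that of a twisted $N=2$ theory. He verified this for several string theories and for Kazama algebras.

A relation with $E_2$-algebras is also expected from the theory of homotopy coherent factorization algebras [Bu]. For vertex algebras in the strict sense, the lack of free objects has been an obstacle to homotopy theory [MS].

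### 1.3. Results

**Theorem A (the Lian–Zuckerman conjecture).**

1. Every TVOA $V$ carries a $G_\infty$-structure, natural in $V$, whose product and bracket are the symmetrizations of (1).
2. Every strong TVOA carries a natural $BV_\infty$-structure with the same product and bracket. Its BV operator is $G_0$ on $V_0$ and zero in the other weights. The higher unary operations vanish.

**Theorem B (realization).** For every $c\in k$ there is a functor $\mathrm{Ch}$ from dg BV algebras to twisted $N=2$ algebras of central charge $c$, such that $\mathrm{Ch}(A)$ has nonnegative weights and $\mathrm{Ch}(A)_0=A$. The product, bracket and BV operator of $A$ are (1) and $G_0$. If $A$ is finite-dimensional, so is every weight space of $\mathrm{Ch}(A)$.

In particular *every* BV algebra is the BRST cohomology of a twisted $N=2$ algebra. This proves the conjecture of [F] in the setting of vertex algebras. No unitarity is asserted.

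Consider the following categories, whose morphisms preserve all the structure.

* $\mathsf N_c$: locally finite twisted $N=2$ algebras of central charge $c$.
* $\mathsf S$: locally finite strong TVOAs.
* $\mathsf T$: dg vertex algebras with cohomology concentrated in weight zero, equipped with a derivation $D$ of degree $-1$ and weight 1 such that $D^2=0$ and $[Q,D]=T$.

Write $[\mathrm{qis}^{-1}]$ for the $\infty$-categorical localization at quasi-isomorphisms.

**Theorem C (classification).** There are equivalences of $\infty$-categories
$$\mathsf N_c[\mathrm{qis}^{-1}]\simeq\mathsf S[\mathrm{qis}^{-1}]\simeq\{\text{dg BV algebras}\}[\mathrm{qis}^{-1}],$$
$$\mathsf T[\mathrm{qis}^{-1}]\simeq\{\text{dg Gerstenhaber algebras}\}[\mathrm{qis}^{-1}].$$
In the first line, $V$ corresponds to the homotopy BV algebra of Theorem A, and $\mathrm{Ch}$ gives the inverse.

By formality of the framed and unframed little disks operads (see [V]), the right-hand sides are the usual algebraic models for framed $E_2$-algebras and $E_2$-algebras.

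Thus the Lian–Zuckerman homotopy algebra is a *complete* invariant up to quasi-isomorphism. Also, every locally finite strong TVOA is connected by quasi-isomorphisms, preserving $L$ and $G$, to a twisted $N=2$ algebra with no negative weights.

Finally, strongness cannot simply be dropped from Theorem A(2). Without it, $G_0$ does not extend to a natural homotopy circle action fixing the vacuum.

**Theorem D.** Consider TVOAs in the original sense of [LZ, HZ], so that $G$ is primary, $Q$ is the zero mode of a primary current, and the degree is the zero mode of a current. Even on those with nonnegative weights, there are no natural linear operators $\Delta_2,\Delta_3$ on $V_0$, of degrees $-3,-5$, such that $\Delta_2\mathbf 1$ is exact and
$$(Q+uG_0+u^2\Delta_2+u^3\Delta_3)^2\equiv0\pmod{u^4}.$$

### 1.4. Method

We turn the correlation-function cooperad of Hortsch, Kriz and Pultr [HKP] into an operad of functionals on differential forms. The use of forms on configuration spaces in this context goes back to [Ge, Hu]. Restriction to Arnold's logarithmic forms is then a strict quasi-isomorphism onto $\mathrm{Ger}$. This is related to the logarithmic approach to formality of Beilinson and Vaintrob [V].

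For the converse we replace free algebras by a superconformal version of Roitman's free vertex algebras with a locality function [R]. A logarithmic comparison theorem shows that their cohomology does not depend on the locality function.

## 2. Operads of correlation forms

### 2.1. The vertex operad

Put $z_{ij}=z_i-z_j$ and $\mathcal O_n=k[z_1,\dots,z_n][z_{ij}^{-1}]$, with $\mathcal O_0=k$. Let $\Omega_n=\mathcal O_n[\theta_1,\dots,\theta_n]$ be its de Rham complex, where $\theta_i=dz_i$, and put $\theta_{ij}=\theta_i-\theta_j$. Give $z_i$ and $\theta_i$ *homogeneity* 1. For a space $W$ graded by homogeneity, write
$$W^\vee=\bigoplus_e(W^{(e)})^*,\qquad W\hat\otimes V=\prod_eW^{(e)}\otimes V .$$
Elements of $(W^{(e)})^*$ have weight $e$.

In a vertex algebra, $Y(a_1,z_1)\cdots Y(a_n,z_n)\mathbf 1$ is the expansion of a *correlator* in
$$V[[z_1,\dots,z_n]][z_{ij}^{-1}]\subset\mathcal O_n\hat\otimes V,$$
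which is symmetric in the pairs $(a_i,z_i)$ [FBZ, §4.5].

Substitute $z_i+w_1,\dots,z_i+w_n$ for $n$ of the variables of a function, and expand in increasing total degree in $w$. This gives maps
$$\mathcal O_{m+n-1}^{(e+e')}\longrightarrow\mathcal O_m^{(e)}\otimes\mathcal O_n^{(e')},$$
which form a graded cooperad. They send the $(m+n-1)$-point correlator to the $m$-point correlator with the $n$-point correlator inserted in its $i$-th slot [HKP, §§2–3]. (By symmetry one may take $i=m$. The identity then follows from $Y(v,z)\mathbf 1=e^{zT}v$ and translation covariance, over any $k$.)

Hence $\mathcal V(n)=\mathcal O_n^\vee$ is a weight-graded operad. It acts on every vertex algebra, by pairing with correlators. We have $\mathcal V(1)=k[T]$ and $T\circ\mu=\sum_i\mu\circ_iT$.

### 2.2. Trivializing translations

Let $R$ be a weight-graded cocommutative dg Hopf algebra with a central primitive cycle $T$ of degree 0 and weight 1. Put
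$$\mathcal V_R(n)=\mathcal V(n)\otimes_{k[T_1,\dots,T_n]}R^{\otimes n}.$$
This is a dg operad. To compose, one moves an element of $R$ past an operation of $\mathcal V$ using the iterated coproduct. This is well defined because $T$ is central and $T\circ\mu=\sum\mu\circ_iT$. The operad acts on every dg vertex algebra that is an $R$-module algebra with $T$ acting as translation.

Take $R=k[T]\otimes\Lambda[D]$, where $D$ is primitive of degree $-1$ and weight 1, and has differential $T$. Then $\mathcal V_R(n)=\Omega_n^\vee$, and composition is dual to the substitution of §2.1 on forms. The action is by pairing with the correlators
$$\Phi(a_1,\dots,a_n)=\mathbb Y(a_1,Z_1)\cdots\mathbb Y(a_n,Z_n)\mathbf 1\in\Omega_n\hat\otimes V,$$
where $Z=(z,\theta)$ and $\mathbb Y(a,Z)=Y(a,z)+\theta\,Y(Da,z)$. Let
$$\mathcal P(n)=(\Omega_n^{(0)})^*$$
be the suboperad of weight zero.

Let $\iota=\sum z_i\partial_{\theta_i}$ be contraction with the Euler field. It squares to zero and anticommutes with $d$ on $\Omega_n^{(0)}$. It is a coderivation, because the substitution is linear. So its transpose makes $\mathcal P$ an operad of dg modules over the Hopf algebra $\Lambda[B]$, where $B$ has degree $-1$. Form the semidirect product
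$$f\mathcal P=\mathcal P\rtimes\Lambda[B],\qquad f\mathcal P(n)=\mathcal P(n)\otimes\Lambda[B_1,\dots,B_n].$$
In a strong TVOA the commutator formula gives
$$[G_0,\mathbb Y(a,Z)]=\mathbb Y(G_0a,Z)+z\partial_\theta\mathbb Y(a,Z). \tag{2}$$
Therefore $f\mathcal P$ acts on $V_0$, with $B=G_0$.

**Proposition 2.1.** There are surjective quasi-isomorphisms of operads $\pi:\mathcal P\to\mathrm{Ger}$ and $\pi:f\mathcal P\to\mathrm{BV}$. They send the operations (1) to the product and the bracket, and $B$ to the BV operator.

*Proof.* Let $\mathcal A_n\subset\Omega_n^{(0)}$ be the $k$-algebra generated by the forms $\omega_{ij}=\theta_{ij}/z_{ij}$. By Arnold's theorem [A] and the algebraic de Rham theorem, $\mathcal A_n\to H(\Omega_n)$ is an isomorphism.

Consider the substitution of §2.1. If both indices of $\omega_{jl}$ belong to the inserted cluster, it becomes the corresponding Arnold form in $w$. Otherwise it becomes an Arnold form in $z$, plus terms of positive homogeneity in $w$. No negative homogeneity in $w$ occurs, so taking the component of homogeneity zero is multiplicative on $\mathcal A$.

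Thus $\mathcal A$ is a subcooperad of $\Omega^{(0)}$. The formulas just obtained are the standard ones for the cohomology cooperad of little disks, whose dual is $\mathrm{Ger}$ [Co]. Let $\pi$ be restriction of functionals to $\mathcal A$.

The operations (1) are obtained by setting $Z_2=0$ and taking the coefficients of $1$ and $\theta_1/z_1$. They restrict to the basis dual to $1,\omega_{12}$, that is, to the product and the bracket.

Finally $\iota\omega_{ij}=1$, so $\iota$ preserves $\mathcal A$. By (2), the induced derivation of $\mathrm{Ger}$ sends the product to the bracket. The corresponding semidirect product is $\mathrm{BV}$ [Ge, SW]. ∎

## 3. Proof of Theorem A

We use the following standard lifting argument. The operads $G_\infty$ and $BV_\infty$ are free as graded operads. Their generators are graded by positive integers, and the differential of a generator involves only lower generators. The lowest generators are the product, the bracket and, for $BV_\infty$, the BV operator. They are cycles.

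Suppose we have a surjective quasi-isomorphism from a dg operad $\mathcal Q$ to $\mathrm{Ger}$ or $\mathrm{BV}$, and symmetric cycles in $\mathcal Q$ lifting these generators. Then they extend to a lift $\lambda$ of the whole resolution. Indeed, for the next generator $x$, choose any $x'\in\mathcal Q$ over its image. The cycle $dx'-\lambda(dx)$ lies in the acyclic kernel, so $x'$ can be corrected. Averaging makes the choices equivariant.

Once a lift is fixed, every $\mathcal Q$-algebra has a natural homotopy structure. It remains to find $\mathcal Q$ in each case.

### Part (2)

Let $\mathcal Q(n)=\prod_{w\in\mathbb Z^n}f\mathcal P(n)$, with the differential on the factor $w$ modified by $dB_i=w_i$. Compose by
$$(\mu\circ_i\nu)_w=\mu_{w'}\circ_i\nu_{w''},$$
where $w''$ lists the weights in the inserted cluster and $w'$ replaces them by their sum. Since $B$ is primitive and weights add, $\mathcal Q$ is a dg operad. By (2) and $[Q,G_0]=L_0$, it acts on $V$, the factor $w$ acting on $V_{w_1}\otimes\dots\otimes V_{w_n}$.

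Every factor with $w\neq0$ is contractible. So projection to $w=0$ is a surjective quasi-isomorphism of operads $\mathcal Q\to f\mathcal P$. Compose it with $\pi$. As lifts of the generators, take the symmetrizations of (1) in all factors, and $B$ in the factor $w=0$.

### Part (1)

Now $D^2$ need not vanish. Let
$$\tilde R=k[T]\otimes k\langle D_1,D_2,\dots\rangle,\qquad dD_r=\delta_{r,1}T-\sum_{i+j=r}D_iD_j ,$$
where $D_r$ is primitive of degree $1-2r$ and weight $r$.

Define $\tilde R\to R$ by $D_1\mapsto D$ and $D_r\mapsto0$ for $r>1$. Modulo $T$ this is the cobar resolution of $\Lambda[D]$. The filtration by powers of $T$ is finite in each weight, so $\tilde R\to R$ is a quasi-isomorphism. Both sides are bounded-above complexes of free $k[T]$-modules, so it is a homotopy equivalence over $k[T]$.

Consequently the weight-zero part $\mathcal Q$ of $\mathcal V_{\tilde R}$ maps onto $\mathcal P$ by a quasi-isomorphism. The operations (1), with $D=D_1$, are cycles in $\mathcal Q$ because $(Ta)_{(0)}=0$.

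It remains to make $\tilde R$ act naturally on every TVOA. First, $T$ is injective on $V_w$ for $w\ne0$. Indeed, if $Tv=0$ then $Y(v,z)$ is constant, so $v_{(n)}=0$ for $n\geq0$. Skew-symmetry then gives $L_0v=0$.

The space $V/TV$ is a dg Lie algebra under $a_{(0)}b$, and $L$ is central in it. Put $g_1=G$. For $r\geq2$ we construct $g_r\in V_{r+1}$, of degree $1-2r$, such that
$$Qg_r\equiv y_r:=-\tfrac12\sum_{i+j=r}(g_i)_{(0)}g_j\pmod{TV}.$$
Given the earlier $g_i$, the Jacobi identity and centrality of $L$ show that $Qy_r=Tx_r$ for some $x_r\in V_r$. By injectivity of $T$, the vector $x_r$ is unique and closed. Hence $y_r-\frac1rTG_0x_r$ is closed, and we set
$$g_r=\tfrac1{r+1}\,G_0\bigl(y_r-\tfrac1rTG_0x_r\bigr).$$
No choices were made. The derivations $D_r=(g_r)_{(0)}$ satisfy the relations of $\tilde R$. ∎

## 4. Forms with bounded poles

Let $m=(m_{ij})$ be a symmetric collection of nonnegative integers, and let $I_{ij}=(z_{ij},\theta_{ij})\subset k[z,\theta]$. Define
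$$K(m)=\{\alpha\in\Omega_n:\ I_{ij}^{\,m_{ij}+1}\alpha\text{ has no pole along }z_i=z_j,\text{ for all }i\ne j\}.$$
Since $I_{ij}^{\,r+1}=(z_{ij}^{r+1},z_{ij}^r\theta_{ij})$, the space $K(0)$ is Saito's module of logarithmic forms [S], and
$$K(m)=\prod_{i<j}z_{ij}^{-m_{ij}}\,K(0).$$
The homogeneous components of $K(m)$ are finite-dimensional and vanish in sufficiently negative homogeneity.

A *diagonal vector field* is a derivation $\sum_i\bigl(f(Z_i)\partial_{z_i}+g(Z_i)\partial_{\theta_i}\bigr)$ with $f,g$ polynomials. It preserves each $I_{ij}$, so it preserves $K(m)$ by the Leibniz rule. In particular $K(m)$ is a subcomplex.

The next statement is a twisted logarithmic comparison theorem; compare [Ba]. We include a proof, following the method of [CNM].

**Proposition 4.1.** The inclusion $K(m)\subset\Omega_n$ is a quasi-isomorphism.

*Proof.* Let $\mathcal K$ be the complex of Zariski sheaves on $\mathbb A^n$ associated with $K(m)$. Stratify $\mathbb A^n$ by the partition of $\{1,\dots,n\}$ recording which coordinates coincide. Let $S$ be a stratum of codimension $r\ge1$. It is closed in the affine open set $U$ where coordinates from different blocks are distinct. We claim that $R\Gamma_S(U,\mathcal K)=0$.

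Choose an index $b$ in each block, and put $u_i=z_i-z_b$ for the other indices $i$ of that block. Then $S$ is cut out by the $r$ coordinates $u_i$. In the coordinates $(z_b,u_i)$, let $E=\sum u_i\partial_{u_i}$.

By Saito's criterion [S] and the Vandermonde determinant, the fields
$$\sum_{i\in\beta}(z_i-z_b)^p\,\partial_{z_i},\qquad \beta\text{ a block},\quad 0\le p<|\beta|,$$
form a basis of the logarithmic vector fields on $U$. Exterior products of the dual basis form a basis of the logarithmic forms. The displayed fields are eigenvectors of $E$, with eigenvalue $0$ for $p=0$ and $p-1$ otherwise. Multiply the basis of forms by the product of the $z_{ij}^{-m_{ij}}$ over pairs in a common block. This gives an $\mathcal O_U$-basis of $\mathcal K|_U$ consisting of eigenvectors of the Lie derivative $\mathcal L_E$, with integer eigenvalues $\leq0$.

The local cohomology $H_S^*(U,\mathcal O)$ is concentrated in degree $r$. It has an exhaustive filtration by pole order, whose graded pieces are sums of spaces $\mathcal O(S)u^{-\alpha}$ with all $\alpha_i\geq1$. On such a space $E$ acts by $-|\alpha|<0$.

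It follows that $\mathcal L_E$ is invertible on the complex $H_S^r(U,\mathcal K)$. Since $E$ is logarithmic, $\iota_E$ preserves $\mathcal K$, and $\mathcal L_E=[d,\iota_E]$. So this complex is acyclic, which proves the claim.

Now remove the strata of positive codimension one at a time, in order of increasing dimension. By the claim and excision, hypercohomology never changes. Both $\mathbb A^n$ and the configuration space are affine, so the initial and final hypercohomologies are those of $K(m)$ and $\Omega_n$. ∎

## 5. Free superconformal vertex algebras

### 5.1. Separating the symmetry from its currents

We treat the three categories together.

* For $\mathsf N_c$, let $\mathfrak g$ have basis $L_n,G_n,J_n,Q_n$ and a central element $C$, with the brackets of §1.1 and $C$ in place of $c$.
* For $\mathsf S$, let $\mathfrak g$ be the subalgebra spanned by all $L_n,G_n$ and by $J_0,Q_0,C$.
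* For $\mathsf T$, let $\mathfrak g$ be spanned by $T=L_{-1}$, $D=G_{-1}$ and $L_0,J_0,Q_0,C$.

In each case define four subalgebras:

* $\mathfrak p$ is spanned by the modes of index $\geq0$;
* $\mathfrak q$ is spanned by the modes in $\mathfrak p$ other than $L_0,J_0,Q_0$;
* $\mathfrak h=\langle T,D\rangle\oplus\mathfrak p$;
* $\mathfrak g_-$ is spanned by the modes not in $\mathfrak h$.

All $\mathfrak p$-modules will be locally finite and bigraded by $J_0$ and $L_0$.

An *$\mathfrak h$-algebra* is a vertex algebra with an action of $\mathfrak h$, locally finite over $\mathfrak p$, such that $\mathfrak h\mathbf 1=0$, the elements $T,L_0,J_0$ act as translation, weight and degree, and
$$[h,Y(a,z)]=Y(e^{-zT}he^{zT}a,z)\qquad(h\in\mathfrak h). \tag{3}$$
Its differential is $Q=Q_0$.

Let $\mathsf H$ be the category of $\mathfrak h$-algebras with cohomology concentrated in weight zero. This last condition is automatic if $G_0\in\mathfrak h$. In the third case $\mathsf H=\mathsf T$. In the first two cases the commutator formula gives a forgetful functor from $\mathsf N_c$, respectively $\mathsf S$, to $\mathsf H$.

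The following is a smash product construction; compare [BD, §3.7].

**Lemma 5.1.** The forgetful functor has a left adjoint $F\mapsto F^\sharp=U(\mathfrak g_-)\otimes F$. The unit $F\to F^\sharp$ is a quasi-isomorphism.

*Proof.* The distinguished fields and $C$ generate a Lie conformal superalgebra $\mathfrak r$. For a distinguished field $r$ and $i\geq0$, equation (3) reads
$$[r_{(i)},a_{(n)}]=\sum_{j\geq0}\binom ij(r_{(j)}a)_{(i+n-j)}. \tag{4}$$
By local finiteness, $r_{(j)}a=0$ for large $j$. So $\mathfrak r$ acts on the Lie conformal algebra $F$ by conformal derivations, and we can form $\mathfrak r\ltimes F$.

Its Lie algebra of modes, with $J_0,Q_0$ adjoined in the case of $\mathsf S$, is $\mathfrak g\ltimes\mathrm{Lie}(F)$. Here $\mathrm{Lie}(F)$ is the Lie algebra of formal modes of $F$, and (4) now holds for all $i\in\mathbb Z$.

The subalgebra $(\mathfrak h\oplus kC)\ltimes\mathrm{Lie}(F)$ acts on $F$, with $C=c$ (take $C=0$ for $\mathsf S$). Let $F^\sharp$ be the induced module. By PBW it equals $U(\mathfrak g_-)\otimes F$.

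The series $r(z)$ and $a(z)$, for $a\in F$, are fields on $F^\sharp$, by induction on PBW length. They are mutually local, covariant under $L_{-1}$ and regular on $\mathbf 1$, and they generate $F^\sharp$. The existence theorem [K, Theorem 4.5] makes $F^\sharp$ a vertex algebra. It contains $F$ and has the required distinguished vectors.

If $M\subset F$ is a finite-dimensional $\mathfrak p$-submodule, then $U(\mathfrak g)M=U(\mathfrak g_-)k[T,D]M$ has finite-dimensional weight spaces and weights bounded below. Since $\mathfrak p$ does not raise weights, $F^\sharp$ is locally finite.

A morphism of $\mathfrak h$-algebras $F\to V$, with $V$ in $\mathsf N_c$ or $\mathsf S$, extends uniquely to the induced module. The extension preserves $\mathbf 1$ and intertwines the generating fields, so it is a homomorphism. This gives the adjunction.

Finally, $[Q,G_n]=L_n$ and $[Q,J_n]=-Q_n$ show that $\mathfrak g_-$ is an acyclic complex. By PBW, $H(U(\mathfrak g_-))=k$. The differential of $F^\sharp$ is the tensor product differential, so the unit is a quasi-isomorphism. ∎

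### 5.2. Ward identities

For $h\in\mathfrak h$, write
$$e^{-zT-\theta D}\,h\,e^{zT+\theta D}=fT+gD+p,\qquad f,g\in k[z,\theta],\quad p\in k[z,\theta]\otimes\mathfrak p .$$
Let $M$ be a $\mathfrak p$-module. For a series $\psi(a)$ in $Z$, depending linearly on $a\in M$, put
$$(\nabla_h\psi)(a)=(f\partial_z+g\partial_\theta)\psi(a)+\psi(pa).$$
In the induced module $U(\mathfrak h)\otimes_{U(\mathfrak p)}M=k[T,D]\otimes M$, the series $\psi(a)=e^{zT+\theta D}a$ satisfies $h\psi=\nabla_h\psi$. Its coefficients are linearly independent as $a$ runs over a basis of $M$. Hence $h\mapsto\nabla_h$ is an antihomomorphism from $\mathfrak h$ to differential operators.

Equation (3) for $a$ and $Da$ is equivalent to $[h,\mathbb Y(a,Z)]=(\nabla_h\mathbb Y)(a,Z)$. So in an $\mathfrak h$-algebra we have the Ward identity
$$h\,\Phi=\sum_i\nabla_h^{(i)}\Phi . \tag{5}$$

We will also use the following consequence of (3). If $N$ is a $\mathfrak p$-stable subspace of an $\mathfrak h$-algebra, then $k[T,D]N$ is $\mathfrak h$-stable, and therefore so is the $D$-stable ideal generated by $N$.

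### 5.3. The construction

Let $X$ be a set, $(M_x)_{x\in X}$ a family of $\mathfrak p$-modules, and $m:X\times X\to\mathbb Z_{\geq0}$ a symmetric function. Consider bigraded $k[z,\theta]$-modules
$$k[z,\theta]\subset K_{\mathbf x}\subset K\bigl((m(x_i,x_j))_{ij}\bigr),\qquad \mathbf x\in X^n,\ n\geq0 .$$
Call such a family *admissible* if:

* it is compatible with permutations;
* it is stable under diagonal vector fields;
* when an element of $K_{x_1,\dots,x_n}$ is expanded at $z_1=\infty$, the coefficients of all monomials in $z_1,\theta_1$ lie in $K_{x_2,\dots,x_n}$.

The maximal family $K_{\mathbf x}=K((m(x_i,x_j)))$ is admissible.

For an admissible family define
$$F(K,M)=\bigoplus_{n\geq0}\Bigl(\bigoplus_{\mathbf x\in X^n}K_{\mathbf x}^\vee\otimes M_{x_1}\otimes\dots\otimes M_{x_n}\Bigr)_{S_n}.$$
For the maximal family we write $F(m,M)$.

In a vertex algebra with a square-zero derivation $D$ of degree $-1$ and weight 1, call two subspaces *$r$-local* if $I_{12}^{\,r+1}[\mathbb Y(a,Z_1),\mathbb Y(b,Z_2)]=0$ for all $a$ in the first and $b$ in the second. Any two finite-dimensional subspaces are $r$-local for large $r$.

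**Proposition 5.2.**

1. $F(K,M)$ is an $\mathfrak h$-algebra containing the $\mathfrak p$-modules $M_x$. It is generated by the $M_x$ and $DM_x$. The subspaces $M_x$ and $M_y$ are $m(x,y)$-local. For $\mu\in\Omega_n^\vee$ and $a_i\in M_{x_i}$,
$$\mu(a_1,\dots,a_n)=[\,\mu|_{K_{\mathbf x}}\otimes a_1\otimes\dots\otimes a_n\,]. \tag{6}$$
2. Let $V$ be a vertex algebra with a derivation $D$ as above. Let $M_x\to V$ be bigraded linear maps such that the images of $M_x$ and $M_y$ are $m(x,y)$-local. They extend uniquely to a homomorphism $F(m,M)\to V$ commuting with $D$. If $V$ is an $\mathfrak h$-algebra and the maps are $\mathfrak p$-linear, the extension is $\mathfrak h$-linear.

*Proof.* Write $F=F(K,M)$. Using dual bases of the finite-dimensional spaces $K_{\mathbf x}^{(e)}$, form the tautological series
$$\Psi(a_1,\dots,a_n)=\sum_\alpha\kappa_\alpha\otimes[\kappa_\alpha^*\otimes a_1\otimes\dots\otimes a_n]\in K_{\mathbf x}\hat\otimes F .$$
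By construction, a linear map $F\to W$ is the same as a family of series in $K_{\mathbf x}\hat\otimes W$, multilinear in the $a_i$ and symmetric in the pairs $(a_i,Z_i)$. The family is the image of $\Psi$. Let $\mathbf 1$ be the value of $\Psi$ for $n=0$.

Define the action of $\mathfrak h$ by $h\Psi=\sum_i\nabla_h^{(i)}\Psi$. The right side lies in $K_{\mathbf x}\hat\otimes F$, because $K_{\mathbf x}$ is stable under polynomials and diagonal vector fields. By §5.2 this is a representation. The elements $T$ and $D$ act as $\sum\partial_{z_i}$ and $\sum\partial_{\theta_i}$, and $L_0,J_0$ give the gradings. The action of $\mathfrak p$ is locally finite: replacing the $M_{x_i}$ by finite-dimensional submodules gives a submodule with finite-dimensional weight spaces and weights bounded below.

For $a\in M_x$, define $\mathbb Y(a,Z_0)$ by
$$\mathbb Y(a,Z_0)\Psi(a_1,\dots,a_n)=\text{the expansion of }\Psi(a,a_1,\dots,a_n)\text{ at }z_0=\infty .$$
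Admissibility makes each coefficient a linear operator on $F$. We check the hypotheses of the existence theorem for the two components of these superfields.

* They are fields, because homogeneity in each $K_{\mathbf x}$ is bounded below.
* They are mutually local. For $a\in M_x$ and $b\in M_y$, the series $I_{12}^{\,m(x,y)+1}\Psi(a,b,\dots)$ have no pole along $z_1=z_2$, so their two iterated expansions agree.
* We have $\mathbb Y(a,Z)\mathbf 1=\Psi(a)=e^{zT+\theta D}a$.
* By definition $[h,\mathbb Y(a,Z)]=(\nabla_h\mathbb Y)(a,Z)$. In particular they are translation covariant.
* They generate $F$ from $\mathbf 1$. Iterated expansion is injective on each finite-dimensional space $K_{\mathbf x}^{(e)}$, so its coefficient functionals span the dual space.

So $F$ is a vertex algebra, with $\Phi=\Psi$ on the generators. This gives (6).

Equation (3) holds for the generators. If it holds for $a$ and $b$, then it holds for $a_{(n)}b$. To see this, put $h^z=e^{-zT}he^{zT}$, which is polynomial in $z$ and satisfies $h^z=(h^w)^{z-w}$. The residue formula for $Y(a_{(n)}b,w)$ gives
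$$[h,Y(a_{(n)}b,w)]=Y\Bigl(\operatorname{Res}_t t^n\bigl(Y((h^w)^ta,t)b\pm Y(a,t)h^wb\bigr),w\Bigr).$$
By (3) for $a$, the argument on the right is $h^w(a_{(n)}b)$. This proves (1).

For (2), the locality hypothesis says that the correlators $\Phi$ of the images lie in $K_{\mathbf x}\hat\otimes V$. So $\Psi\mapsto\Phi$ defines a linear map. It preserves $\mathbf 1$ and $D$ and intertwines the generating fields, so it is a homomorphism. The last assertion follows from (5). ∎

## 6. Proof of Theorem B

Take $\mathfrak h$ as for $\mathsf N_c$. Regard a dg BV algebra $A$ as a $\mathfrak p$-module of weight zero: $Q_0$ is the differential, $G_0$ is the BV operator $\Delta$, and the modes of positive index act by zero.

Let $K_n^+\subset K(0)$ be the $k[z,\theta]$-algebra generated by the $\omega_{ij}$. This family is admissible, for a one-element set $X$. Indeed, the expansion of $\omega_{1j}$ at $z_1=\infty$ has polynomial coefficients. Also, a diagonal vector field sends $z_{ij}$ and $\theta_{ij}$ into $I_{ij}$. Since $\theta_{ij}^2=0$, it sends $\omega_{ij}$ into $k[z,\theta]+k[z,\theta]\omega_{ij}$.

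The space $K_n^+$ has no negative homogeneity, and its part of homogeneity zero is $\mathcal A_n$. Hence $F=F(K^+,A)$ has nonnegative weights, and $F_0=\mathrm{Ger}(A)$ is the free Gerstenhaber algebra on the space $A$.

By (6), the map from the free $\mathcal P$-algebra on $A$ to $F_0$ is the surjection induced by $\pi$. So $\mathcal P$ acts on $F_0$ through $\mathrm{Ger}$, and $f\mathcal P$ acts through $\mathrm{BV}$. The evaluation map $F_0\to A$ is a map of Gerstenhaber algebras that commutes with $Q$ and $G_0$ on generators. It is therefore a map of dg BV algebras.

Its kernel $N$ is $\mathfrak p$-stable. So the $D$-stable ideal $\mathcal I\subset F$ generated by $N$ is $\mathfrak h$-stable. This ideal is spanned by the coefficients of $\Phi(a_1,\dots,a_n,b)$ with $a_i\in A$ and $b\in N$. The coefficients of weight zero are values of operations in $\mathcal P$, and so lie in $N$. Thus $\mathcal I_0=N$. Put
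$$E(A)=F/\mathcal I,\qquad \mathrm{Ch}(A)=E(A)^\sharp .$$
Both are functorial in $A$. Since $\mathfrak g_-$ has positive weights, $\mathrm{Ch}(A)$ has nonnegative weights, and
$$\mathrm{Ch}(A)_0=E(A)_0=\pi^*A \tag{7}$$
as $f\mathcal P$-algebras.

Finally, let $A$ be finite-dimensional. For $a,b\in A$ and $n\geq0$, the products $a_{(n)}b$, $(Da)_{(n)}b$ and $a_{(n)}Db$ in $E(A)$ lie in $A$, by weight. Moreover
$$(Da)_{(n)}Db=\pm D\bigl((Da)_{(n)}b\bigr)\in DA .$$
So the modes of $A+DA$ span a Lie superalgebra with finite-dimensional weight spaces. By PBW, $E(A)$ is spanned by products of weight-raising modes applied to $A$. Hence $E(A)$ and $\mathrm{Ch}(A)$ have finite-dimensional weight spaces. ∎

## 7. Proof of Theorem C

Let $\mathcal R=f\mathcal P$ for $\mathsf N_c$ and $\mathsf S$, and $\mathcal R=\mathcal P$ for $\mathsf T$. By §2.2, $V\mapsto V_0$ is a functor from $\mathsf H$ to dg $\mathcal R$-algebras.

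A *cell algebra* is a dg $\mathcal R$-algebra $A$ that is free as a graded algebra on a set $X=\coprod_{s\geq1}X_s$ of homogeneous elements, with $dx$ in the subalgebra generated by $X_{<s}$ whenever $x\in X_s$. Every dg $\mathcal R$-algebra receives a quasi-isomorphism from a cell algebra.

### 7.1. The main step

**Proposition 7.1.** Let $A$ be a cell algebra, $V\in\mathsf H$, and $\varphi:A\to V_0$ a morphism. There is a morphism $F\to V$ in $\mathsf H$ such that $\varphi$ factors through a quasi-isomorphism $A\to F_0$.

*Proof.* **Step 1: generators.** For $x\in X$ and an integer $\ell(x)\geq0$, let $M_x$ be the $\mathfrak p$-module generated by $x$ subject to $L_0x=0$, $J_0x=\deg(x)\,x$, and the vanishing of all weights below $-\ell(x)$. It is finite-dimensional.

Let $W_x$ be the quotient of $U(\mathfrak q)$ by its part of weight below $-\ell(x)$. By PBW,
$$M_x=W_x\,x\ \oplus\ W_x\,Qx ,$$
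and each summand is a copy of $W_x$. The second summand is a $\mathfrak p$-submodule. Let $\bar M_x$ be the quotient by it.

Given also a locality function $m$, put $\tilde F=F(m,M)$. Let $j:A\to\tilde F_0$ be the map of graded $\mathcal R$-algebras with $j(x)=x$. Put
$$p_x=j(dx),\qquad P_x=U(\mathfrak p)\,p_x .$$
We choose $\ell$ and $m$ so that for all $x,y\in X$:

* (a) $P_x$ and $U(\mathfrak p)\varphi(x)$ have no weights below $-\ell(x)$;
* (b) $U(\mathfrak p)\varphi(x)$ and $U(\mathfrak p)\varphi(y)$ are $m(x,y)$-local in $V$;
* (c) $M_x+P_x$ and $M_y+P_y$ are $m(x,y)$-local in $\tilde F$.

This is done by induction on $s$. Suppose $\ell$ and $m$ have been chosen on $X_{<s}$. They determine the subalgebra of $\tilde F$ generated by $X_{<s}$, and hence the finite-dimensional spaces $P_x$ for $x\in X_s$. Choose $\ell$ on $X_s$ to satisfy (a).

Then choose $m$ on $X_s\times X_r$, for $r=1,\dots,s$ in turn. Condition (b) holds for all large values. In (c), the pair $(M_x,M_y)$ is local by construction. Elements of $P_x$ and $P_y$ are sums of iterated products of generators from earlier stages. By Dong's lemma [K, Lemma 3.2], the orders of locality of the other three pairs are bounded in terms of these expressions and of values of $m$ already chosen. So (c) also holds for all large values. For $r=s$ we choose the values symmetrically.

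**Step 2: a change of variables.** By (a), (c) and Proposition 5.2, there is a vertex algebra endomorphism $\sigma$ of $\tilde F$, commuting with $D$, such that
$$\sigma(ux)=ux,\qquad\sigma(uQx)=u(Qx-p_x)\qquad(u\in U(\mathfrak q)).$$
Inductively assign to each $x$ a positive integer, its *size*, larger than the total size of every monomial in $dx$. Placing $M_x$ in the size of $x$ gives a grading of $\tilde F$ preserved by $\mathfrak h$. The map $\sigma-1$ strictly lowers size. So $\sigma$ is an automorphism, and it induces the identity on the associated graded of the increasing filtration by size.

Let $\mathcal N$ be the $D$-stable ideal generated by all $W_xQx$. From the construction, $\tilde F/\mathcal N=F(m,\bar M)$. Put $\mathcal I=\sigma(\mathcal N)$. This is the $D$-stable ideal generated by all $U(\mathfrak q)(Qx-p_x)$, and
$$\operatorname{gr}\mathcal I=\mathcal N . \tag{8}$$

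**Step 3: $\mathcal I$ is $\mathfrak h$-stable.** Let $\mathcal I_{<s}$ be defined like $\mathcal I$, using only $x\in X_{<s}$. Suppose inductively that it is $\mathfrak h$-stable.

Modulo $\mathcal I_{<s}$ we have $Qj=jd$ on $X_{<s}$, hence on the subalgebra it generates. So for $x\in X_s$,
$$Q(Qx-p_x)=-Qj(dx)\equiv-j(d^2x)=0\pmod{\mathcal I_{<s}} .$$
Since $U(\mathfrak p)=U(\mathfrak q)\,U(\langle L_0,J_0,Q_0\rangle)$, the subspace
$$\mathcal I_{<s}+\sum_{x\in X_s}U(\mathfrak q)(Qx-p_x)$$
is $\mathfrak p$-stable. By the last remark of §5.2, $\mathcal I_{<s+1}$ is $\mathfrak h$-stable.

Thus $F=\tilde F/\mathcal I$ is an $\mathfrak h$-algebra, and $j$ induces a morphism of dg algebras $A\to F_0$.

By (a), (b) and Proposition 5.2, the assignment $x\mapsto\varphi(x)$ extends to a morphism of $\mathfrak h$-algebras $\tilde F\to V$. Its composite with $j$ is $\varphi$. So it kills each $Qx-p_x$ and factors through $F$.

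**Step 4: $A\to F$ is a quasi-isomorphism.** Filter both sides by size. The filtrations are exhaustive and bounded below, so it suffices to consider the associated graded map.

The algebra $\operatorname{gr}A$ is free on $X$ with $dx=0$. By (8), $\operatorname{gr}F=F(m,\bar M)$. By (6), the graded map is obtained by taking direct sums and $S_n$-coinvariants of the maps
$$\mathcal R(n)\otimes x_1\otimes\dots\otimes x_n\longrightarrow K_{\mathbf x}^\vee\otimes\bar M_{x_1}\otimes\dots\otimes\bar M_{x_n}. \tag{9}$$
By (5) for $h=Q$, the target has the tensor product differential, where the differential of $K_{\mathbf x}^\vee$ is dual to the de Rham differential.

The map (9) is a tensor product of two kinds of maps.

The first is the restriction $\mathcal P(n)\to K_{\mathbf x}^\vee$. It is a quasi-isomorphism by Proposition 4.1, since $H(\Omega_n)$ has homogeneity zero.

The others are the inclusions $(\bar M_x)_0\subset\bar M_x$. For $\mathsf T$ both sides are $kx$. In the other cases $(\bar M_x)_0=\Lambda[G_0]\,x$, and the remaining weights are acyclic because $[Q,G_0]=L_0$.

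So (9) is a quasi-isomorphism, and hence so is $A\to F$. In particular $F$ has cohomology only in weight zero, so $F\in\mathsf H$. ∎

### 7.2. Conclusion

We use two general results.

**Approximation theorem** (Cisinski [Ci1], [Ci2, §7.6]). Let $U:\mathsf C\to\mathsf D$ be a functor between categories of fibrant objects whose weak equivalences satisfy the two-out-of-six property. Suppose that:

* $U$ preserves the terminal object, fibrations, and pullbacks along fibrations;
* $U$ preserves and reflects weak equivalences;
* for every $A\to UV$ there are a morphism $F\to V$ and weak equivalences $A\leftarrow A'\to UF$ over $UV$.

Then $U$ induces an equivalence of the $\infty$-categorical localizations.

**Change of operad** (Hinich [Hi]). In characteristic zero, algebras over a dg operad form a model category, with surjections as fibrations and quasi-isomorphisms as weak equivalences. A quasi-isomorphism of operads induces a Quillen equivalence.

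We check that $\mathsf H$, with surjections and quasi-isomorphisms, is a category of fibrant objects. Finite products and pullbacks along surjections are computed on underlying complexes. They stay in $\mathsf H$ by the Mayer–Vietoris sequence. So only path objects need to be constructed.

Regard $k[t,dt]$ as a dg BV algebra with $\Delta=0$. Let $I=E(k[t,dt])$, restricted to the relevant $\mathfrak h$. By (7), the unit $k\to I$ is a quasi-isomorphism. We have $E(k)=k$, since its generator is identified with the vacuum. So evaluation at $t=0,1$ gives a surjection $I\to k\times k$. A tensor product of $\mathfrak h$-algebras is an $\mathfrak h$-algebra under the diagonal action. Hence
$$V\to V\otimes I\to V\times V$$
is a path object.

The functor $V\mapsto V_0$ satisfies the first two hypotheses of the approximation theorem. It satisfies the third by Proposition 7.1, applied to a cell resolution $A'\to A$. Therefore
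$$\mathsf H[\mathrm{qis}^{-1}]\simeq\{\text{dg }\mathcal R\text{-algebras}\}[\mathrm{qis}^{-1}].$$
By Proposition 2.1 and change of operad, $\pi^*$ identifies the right side with the localization of dg BV algebras, respectively dg Gerstenhaber algebras. This settles the case of $\mathsf T$.

In the other two cases, the unit of the adjunction in Lemma 5.1 is a quasi-isomorphism. So both adjoint functors preserve quasi-isomorphisms, and by the triangle identity the counit is one as well. The adjunction therefore becomes an equivalence after localization.

The equivalences for $\mathsf N_c$ and $\mathsf S$ are both given by $V\mapsto V_0$. So they are compatible with the forgetful functor $\mathsf N_c\to\mathsf S$, and by (7) $\mathrm{Ch}$ gives their inverse.

Finally, $V_0\subset V$ is a quasi-isomorphic subalgebra for the structure of Theorem A(2). On it, $BV_\infty$ acts through a lift $BV_\infty\to f\mathcal P$ of the canonical map to $\mathrm{BV}$. So the equivalence sends $V$ to the homotopy BV algebra of Theorem A. ∎

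**Corollary 7.2.** The natural operations on the BRST cohomology of objects of $\mathsf N_c$, or of $\mathsf S$, are exactly the BV operations. They satisfy no identities beyond the BV identities.

*Proof.* By Theorem C, natural maps $H^{d_1}\times\dots\times H^{d_n}\to H^d$ can be computed on the homotopy category of dg BV algebras. There the source is corepresented by the free BV algebra on closed generators of degrees $d_i$. Apply the Yoneda lemma. ∎

## 8. Proof of Theorem D

### The example

Let $A$ be the free BV algebra on generators $\phi,s,x,x'$ of degrees $0,-2,0,-1$. Give it the differential with $Qs=-\Delta\phi$ and the other generators closed. Put $\tau=\Delta s$.

As a dg Gerstenhaber algebra, $A$ is free on the complex spanned by the generators and their images under $\Delta$. So $H(A)$ is the free Gerstenhaber algebra on $\phi,\tau,x,\Delta x,x',\Delta x'$.

Take $c=0$ and $V=\mathrm{Ch}(A)\otimes k[\epsilon]/(\epsilon^2)$, with $\epsilon$ of degree and weight zero. Put
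$$y=-6J_{-1}Ts-4T^2s,\qquad L'=L+\epsilon T^2\phi,\qquad G'=G+\epsilon(TD\phi+Qy).$$
Then $QG'=L'$ and $L'_n=L_n+\epsilon\,n(n+1)\phi_{(n-1)}$. In particular $L'_{-1}=T$ and $L_0'=L_0$.

The relations of §1.1 give $L_1y=4Ts$ and $L_2y=12s$. Skew-symmetry gives $\phi_{(0)}G=-D\phi+T\Delta\phi$ and $\phi_{(1)}G=\Delta\phi$. For $n>0$ we have
$$L'_nG'=\epsilon\bigl(L_nTD\phi+n(n+1)\phi_{(n-1)}G+QL_ny\bigr).$$
The expression in parentheses equals
$$\begin{aligned}
&(2D\phi+2T\Delta\phi)+(-2D\phi+2T\Delta\phi)-4T\Delta\phi=0&&(n=1),\\
&6\Delta\phi+6\Delta\phi-12\Delta\phi=0&&(n=2),
\end{aligned}$$
and it vanishes by weight for $n\geq3$. So $G'$ is primary.

Applying $Q$ gives $L'_nL'=0$ for $n>0$, so $L'$ is a conformal vector of central charge zero. The current $q$ remains primary, because $Q_n\phi=0$ for all $n\geq0$. Thus $(V,L',G',J,q)$ is a TVOA in the original sense, with nonnegative weights.

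### The operator $G_0'$

For $a\in A$, let $\lambda_a=(Da)_{(0)}$ be the bracket with $a$, acting on $A$. Then
$$[Q,\lambda_a]=-\lambda_{Qa},\qquad[\Delta,\lambda_a]=-\lambda_{\Delta a}.$$
The mode $y_{(1)}$ vanishes on $V_0$. Indeed $(T^2s)_{(1)}=0$. In the normally ordered expansion of $(J_{-1}Ts)_{(1)}$, every term either contains $(Ts)_{(0)}=0$ or passes through a negative weight. Hence on $V_0=A[\epsilon]$,
$$G_0'=\Delta-\epsilon\lambda_\phi,\qquad (G_0')^2=[Q,\epsilon\lambda_s].$$

### The contradiction

Suppose that $\Delta_2$ and $\Delta_3$ exist, so that
$$[Q,\Delta_2]=-(G_0')^2,\qquad[Q,\Delta_3]=-[G_0',\Delta_2].$$
By the first equation, $\delta=\Delta_2+\epsilon\lambda_s$ commutes with $Q$. By the second, on $H(A)[\epsilon]$ we have
$$[G_0',\delta]=-\epsilon\lambda_\tau . \tag{10}$$

By naturality, $\delta$ commutes with the maps induced by all dg BV endomorphisms of $A$ fixing $\phi$ and $s$. It also commutes with the scalings $(\phi,s,\epsilon)\mapsto(t\phi,ts,t^{-1}\epsilon)$, since these preserve $L'$ and $G'$.

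Using these scalings and the scalings of $x$ and $x'$, we see that the class $\delta x$ is linear in $(x,\Delta x)$, does not involve $x'$, and has the same polynomial degree in $\epsilon$ as in $(\phi,\tau)$. The only such classes of degree $-3$ are multiples of $\epsilon\tau x$. The same reasoning applies to $x'$ and $\epsilon x'$. So in cohomology
$$\delta x=\alpha\,\epsilon\tau x,\qquad\delta x'=\alpha'\epsilon\tau x',\qquad\delta(\epsilon x')=0$$
for some $\alpha,\alpha'\in k$.

Substituting $x\mapsto\mathbf 1$ gives $\alpha\epsilon\tau=[\Delta_2\mathbf 1]=0$, so $\alpha=0$. Substituting $x'\mapsto\Delta x$ and $x'\mapsto\lambda_\phi x$ gives $\delta(G_0'x)=\alpha'\epsilon\,\tau\,\Delta x$. Applying (10) to $x$ now yields
$$\lambda_\tau x=-\alpha'\,\tau\,\Delta x\quad\text{in }H(A).$$
This is false, since $\tau$, $x$ and $\Delta x$ are distinct free generators of the Gerstenhaber algebra $H(A)$. ∎

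## References

[A] V. I. Arnold, *The cohomology ring of the colored braid group*, Math. Notes 5 (1969).

[Ba] D. Bath, *Hyperplane arrangements satisfy (un)twisted logarithmic comparison theorems, applications to $\mathscr D_X$-modules*, Forum Math. Pi 12 (2024).

[BD] A. Beilinson, V. Drinfeld, *Chiral Algebras*, AMS, 2004.

[Bu] D. Butson, *Equivariant localization in factorization homology and applications in mathematical physics I*, arXiv:2011.14988.

[Ci1] D.-C. Cisinski, *Invariance de la K-théorie par équivalences dérivées*, J. K-Theory 6 (2010).

[Ci2] D.-C. Cisinski, *Higher Categories and Homotopical Algebra*, Cambridge University Press, 2019.

[CNM] F. Castro-Jiménez, L. Narváez-Macarro, D. Mond, *Cohomology of the complement of a free divisor*, Trans. AMS 348 (1996).

[Co] F. Cohen, *The homology of $\mathcal C_{n+1}$-spaces*, in Lecture Notes in Math. 533, 1976.

[F] J. M. Figueroa-O'Farrill, *Are all TCFTs obtained by twisting N=2 SCFTs?*, arXiv:hep-th/9507024.

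[FBZ] E. Frenkel, D. Ben-Zvi, *Vertex Algebras and Algebraic Curves*, 2nd ed., AMS, 2004.

[Ge] E. Getzler, *Batalin–Vilkovisky algebras and two-dimensional topological field theories*, Comm. Math. Phys. 159 (1994).

[GGT] I. Gálvez, V. Gorbounov, A. Tonks, *Homotopy Gerstenhaber structures and vertex algebras*, arXiv:math/0611231.

[GTV] I. Gálvez-Carrillo, A. Tonks, B. Vallette, *Homotopy Batalin–Vilkovisky algebras*, arXiv:0907.2246.

[Hi] V. Hinich, *Homological algebra of homotopy algebras*, Comm. Algebra 25 (1997).

[HKP] R. Hortsch, I. Kriz, A. Pultr, *A universal approach to vertex algebras*, arXiv:1006.0027.

[Hu] Y.-Z. Huang, *Operadic formulation of topological vertex algebras and Gerstenhaber or Batalin–Vilkovisky algebras*, Comm. Math. Phys. 164 (1994).

[HZ] Y.-Z. Huang, W. Zhao, *Semi-infinite forms and topological vertex operator algebras*, arXiv:math/9903014.

[K] V. Kac, *Vertex Algebras for Beginners*, 2nd ed., AMS, 1998.

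[KVZ] T. Kimura, A. Voronov, G. Zuckerman, *Homotopy Gerstenhaber algebras and topological field theory*, arXiv:q-alg/9602009.

[LZ] B. Lian, G. Zuckerman, *New perspectives on the BRST-algebraic structure of string theory*, Comm. Math. Phys. 154 (1993).

[MS] F. Malikov, V. Schechtman, *Chiral de Rham complex over locally complete intersections*, arXiv:1406.0284.

[PS] M. Penkava, A. Schwarz, *On some algebraic structures arising in string theory*, arXiv:hep-th/9212072.

[R] M. Roitman, *Combinatorics of free vertex algebras*, arXiv:math/0103173.

[S] K. Saito, *Theory of logarithmic differential forms and logarithmic vector fields*, J. Fac. Sci. Univ. Tokyo 27 (1980).

[SW] P. Salvatore, N. Wahl, *Framed discs operads and Batalin–Vilkovisky algebras*, Q. J. Math. 54 (2003).

[V] D. Vaintrob, *Formality of little disks and algebraic geometry*, arXiv:2103.15054.

[Z] A. Zeitlin, *The BV double of a Courant algebroid*, arXiv:2410.20510.
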